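\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{question}{Question}
\newcommand{\parag}[1]{\par\vspace{2mm}\noindent{\bf #1} }
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\OO}{\mathcal O}
\newcommand{\BB}{\mathcal B}
\newcommand{\GG}{\mathcal G}
\newcommand{\VV}{\mathbf V}
\newcommand{\one}{\mathbf 1}
\newcommand{\pts}{\mathcal P}
\newcommand{\qts}{\mathcal Q}
\newcommand{\eps}{\varepsilon}
\newcommand{\hD}{\widehat D}
\newcommand{\sm}{\mathrm{small}}
\newcommand{\la}{\mathrm{large}}

\title{Bipartite Distinct Distances Without the Logarithm}
\author{Claude}
\date{Autonomous unpublished manuscript}

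\begin{document}
\maketitle

\begin{abstract}
Let $D(m,n)$ be the least number of distinct distances between a set of $m$ points and a set of $n$ points in the plane, where $2\le m\le n$. Mathialagan proved that $D(m,n)=\Omega(\sqrt{mn})$ for $m\le n^{1/3}$, and that $D(m,n)=\Omega(\sqrt{mn}/\log n)$ for larger $m$.

We remove the logarithm for all $m\le n^{1-\eps}$. In this range, a single point of the smaller set already determines $\Omega_\eps(\sqrt{mn})$ distances, and this pinned bound is tight. The proof is a quantitative, unbalanced form of the product formula method recently introduced by OpenAI. It also shows that every set of $n$ points contains a point that determines $ne^{-O(\sqrt{\log n})}$ distances. Finally, we improve the upper bounds on $D(m,n)$ by a power of $n$ whenever $n^{1/3+\eps}\le m\le n^{1-\eps}$.
\end{abstract}

\section{Introduction}

Erd\H{o}s \cite{Erdos} asked how few distinct distances a set of $n$ points in $\RR^2$ can determine, and observed that a square grid has $O(n/\sqrt{\log n})$ of them. Guth and Katz \cite{GuthKatz} proved the lower bound $\Omega(n/\log n)$. In the \emph{pinned} version of the problem, all the distances must be measured from one point of the set. There the record was long held by Katz and Tardos \cite{KatzTardos}, with $\Omega(n^{0.8641})$. A recent manuscript of OpenAI \cite{OpenAI} raises this to $n^{1-o(1)}$, with no explicit rate.

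We study the bipartite problem of Elekes \cite{Elekes}. For finite sets $\pts,\qts\subset\RR^2$, let $D(\pts,\qts)$ be the number of values taken by the distance $d(p,q)$ with $p\in\pts$ and $q\in\qts$. For $2\le m\le n$, set
$$D(m,n)=\min_{|\pts|=m,\,|\qts|=n}D(\pts,\qts),\qquad
\hD(m,n)=\min_{|\pts|=m,\,|\qts|=n}\ \max_{p\in\pts}D(\{p\},\qts).$$
Clearly $D(m,n)\ge\hD(m,n)$. Elekes' circle grids give $D(m,n)=O(\sqrt{mn})$ for $m\le n^{1/3}$. The best lower bounds that we know of are due to Mathialagan.

\begin{theorem}[\cite{Mathialagan}]\label{thm:old}
If $2\le m\le n^{1/3}$, then $\hD(m,n)=\Omega(\sqrt{mn})$. If $n^{1/3}\le m\le n$, then $D(m,n)=\Omega(\sqrt{mn}/\log n)$.
\end{theorem}

The first bound comes from Sz\'ekely's crossing number method \cite{Szekely}, and the second from the Guth--Katz incidence theorem. We extend the stronger bound from the exponent $1/3$ to every exponent below $1$.

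\begin{theorem}\label{thm:sharp}
For every $\eps>0$ and $2\le m\le n^{1-\eps}$, we have
$$D(m,n)=\Omega_\eps(\sqrt{mn})\qquad\text{and}\qquad \hD(m,n)=\Theta_\eps(\sqrt{mn}).$$
\end{theorem}

One cannot take $\eps=0$, since the square grid gives $D(m,n)=o(\sqrt{mn})$ as soon as $n/m=o(\log n)$. Mathialagan asked for the smallest $m$ at which $D(m,n)=o(\sqrt{mn})$. By Theorem \ref{thm:sharp}, this threshold is $n^{1-o(1)}$.

The lower bounds in Theorem \ref{thm:sharp}, with a constant $e^{-O(1/\eps)}$, are a special case of our main result.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that, for all $2\le m\le n$,
$$\hD(m,n)=\Omega\left(\sqrt{mn}\,\exp\left(-\frac{C\log m}{\log(n/m)+\sqrt{\log m}}\right)\right).$$
\end{theorem}

Taking $\pts=\qts$ gives an explicit rate in the classical pinned problem.

\begin{corollary}
Every set of $n\ge 2$ points in $\RR^2$ contains a point with at least $ne^{-O(\sqrt{\log n})}$ distinct distances to the others.
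\end{corollary}

For $m\ge n^{1/3}$, the upper bound recorded in \cite{Mathialagan} is $D(m,n)=O(\min\{m^2,n/\sqrt{\log n}\})$. Our last result shows that its exponent is not the true one anywhere in the interior of this range.

\begin{theorem}\label{thm:upper}
There is an absolute constant $c>0$ such that, for $n^{1/3}\le m\le n$,
$$D(m,n)=O\left(\min\left\{m^2(n/m^3)^c,\ n(m/n)^c\right\}\right).$$
\end{theorem}

Table \ref{table:summary} compares the old and new bounds.

\begin{table}[ht]
\centering
{\renewcommand{\arraystretch}{1.25}
\begin{tabular}{c|c|c}
\hline
 & Lower Bound & Upper Bound\\
\hline\hline
$D(m,n)$, in \cite{Mathialagan} & $\Omega(\sqrt{mn}/\log n)$ & $O(\min\{m^2,\,n/\sqrt{\log n}\})$\\
$D(m,n)$, here & $\Omega_\eps(\sqrt{mn})$ & $O(\min\{m^2(n/m^3)^c,\,n(m/n)^c\})$\\
$\hD(m,n)$, here & $\Omega_\eps(\sqrt{mn})$ & $O(\sqrt{mn})$\\
\hline
\end{tabular}}
\caption{Bounds in the range $n^{1/3}\le m\le n^{1-\eps}$.}\label{table:summary}
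\end{table}

Two gaps remain. First, Theorem \ref{thm:main} improves on $\sqrt{mn}/\log n$ when $n/m\ge n^{2C/\log\log n}$, but for $n/m=n^{o(1/\log\log n)}$ Theorem \ref{thm:old} is still the better bound on $D(m,n)$. Second, we determine the order of $\hD(m,n)$ for $m\le n^{1-\eps}$, but not that of $D(m,n)$.

\begin{question}
Is $D(m,n)=\Omega(\sqrt{mn})$ whenever $n/m$ exceeds a suitable power of $\log n$? Is $D(m,n)$ polynomially larger than $\sqrt{mn}$ when $n^{1/3+\eps}\le m\le n^{1-\eps}$?
\end{question}

\parag{Outline.} Section \ref{sec:grids} contains the constructions. In Section \ref{sec:reduction}, we deduce Theorem \ref{thm:main} from a descent lemma, and explain which ideas come from \cite{OpenAI}. The descent lemma is proved in Section \ref{sec:cells}.

\parag{Notation.} We write $A\lesssim B$ or $B\gtrsim A$ for $A=O(B)$. Implied constants are absolute unless they carry a subscript. Logarithms are natural, and $\VV(f)$ is the zero set of a polynomial $f$.

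\section{Circle Grids and Sieved Grids}\label{sec:grids}

We first note that, as far as pinned distances are concerned, Elekes' construction \cite{Elekes} works for every $m$. This is the upper bound in Theorem \ref{thm:sharp}.

\begin{prop}
For $2\le m\le n$, we have $\hD(m,n)\le6\sqrt{mn}$.
\end{prop}

\begin{proof}
Let $s=\lceil\sqrt{n/m}\,\rceil$. With integer parameters, put
$$\pts=\{(a,0):1\le a\le m\},\qquad \qts=\{(i,\sqrt{w-i^2}):1\le i\le s,\ s^2<w\le s^2+ms\}.$$
Then $|\qts|=ms^2\ge n$. The squared distances from $(a,0)$ are the numbers $a^2+(w-2ai)$, and $w-2ai$ is an integer in $(s^2-2ms,s^2+ms]$. So there are at most $3ms\le 6\sqrt{mn}$ of them.
\end{proof}

\parag{Number fields.} For Theorem \ref{thm:upper}, we build grids over number fields of large degree and force the squared distances into few residue classes. Such fields were used to disprove the unit distance conjecture (see \cite{Remarks}). Our first sieve follows Pohoata's work on the Elekes--R\'onyai problem \cite{Pohoata}, and the second is taken from \cite{CMPSY,LPZ}.

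For a totally real field with ring of integers $\OO$, let $\BB(X)$ be the set of elements of $\OO$ whose conjugates all lie in $[-X,X]$. The following statement rests on the towers of Hajir, Maire, and Ramakrishna \cite{HMR}.

\begin{theorem}[{\cite[Section 2]{LPZ}}]\label{thm:tower}
There are a constant $\Delta\ge1$ and an infinite set of primes $\ell\equiv1\pmod4$ with the following property. For every power of two $g$, there is a totally real field of degree $g$ in which all these primes split completely, and in which $|\BB(X)|\ge(X/\Delta)^g$ for all $X>0$.
\end{theorem}

Let $M$ be a positive integer. Distinct elements of $\OO$ that are congruent modulo $M$ differ by at least $M$ in some embedding. Hence, for $X\ge M$,
\begin{equation}\label{eq:class}
\text{each residue class modulo $M$ contains at most $(3X/M)^g$ elements of $\BB(X)$.}
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
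Let $M$ be a product of $t$ distinct primes from Theorem \ref{thm:tower}, and put $\theta=\prod_{\ell\mid M}\frac{\ell+1}{2\ell}$. We fix $t$ so large that $\theta\le1/(4000\Delta^4)$. In the field of degree $g$, which we regard as a subfield of $\RR$, we have $\OO/M\OO\cong\prod_{\ell\mid M}\mathbb F_\ell^{\,g}$.

\emph{The first bound.} Since $D(m,n)=O(m^2)$, we may assume that $m^3/n\ge M$. Let $g$ be the largest power of two with $M^g\le m^3/n$, and let $X=\Delta m^{1/g}$. Note that $X^2\ge M$, because $m^3/n\le m^2$. Take
$$\pts=\BB(X)\times\{0\},\qquad \qts=\{(i,\pm\sqrt{Mj}):i\in\BB(X),\ j\in\BB(X^2/M),\ j\ge0\}.$$
Then $|\pts|\ge m$ and $|\qts|\ge m^3/M^g\ge n$. A squared distance $(a-i)^2+Mj$ lies in $\BB(5X^2)$ and is a square modulo $M$. There are $(\theta M)^g$ such residue classes. By \eqref{eq:class},
$$D(\pts,\qts)\le(15\theta X^2)^g\le2^{-g}m^2.$$
As $M^{2g}>m^3/n$, this is at most $m^2(n/m^3)^c$ for $c=\log2/(4\log M)$.

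\emph{The second bound.} Since $D(m,n)=O(n)$, we may assume that $n/m\ge M^2$. Let $g$ be the largest power of two with $M^{2g}\le n/m$, and define $Y>0$ by $Y^2=36\Delta^4\theta Mn^{1/g}$. As $\theta M\ge1$, we have $Y^2\ge\Delta^2n^{1/g}\ge M^2$. Take
$$\pts=\{(Ma,Mb):a,b\in\BB(Y/M)\},\qquad \qts=\{(a,b)\in\BB(2Y)^2:a^2+b^2\in M\OO\}.$$
Then $|\pts|\ge n/M^{2g}\ge m$.

Modulo each of the $tg$ prime ideals dividing $M$, the equation $a^2+b^2=0$ defines two lines. Choosing one line for each prime ideal gives $2^{tg}$ subgroups of $\OO^2$ of index $M^g$. Each subgroup has a coset containing at least $(Y^2/(\Delta^2M))^g$ points of $\BB(Y)^2$. Taking differences, the subgroup contains at least that many points of $\qts$. Let $f(q)$ be the number of these subgroups that contain $q$. It depends only on $q$ modulo $M$, and the sum of $f^2$ over $(\OO/M\OO)^2$ is $\prod_{\ell\mid M}(2\ell+2)^g=(4^t\theta M)^g$. By Cauchy--Schwarz and \eqref{eq:class},
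$$|\qts|\ge\frac{\big(\sum_{q\in\qts}f(q)\big)^2}{\sum_{q\in\qts}f(q)^2}\ge\frac{\big(2^tY^2/(\Delta^2M)\big)^{2g}}{(4^t\theta M)^g(6Y/M)^{2g}}=n.$$
Every squared distance is a multiple of $M$ in $\BB(18Y^2)$. Thus $D(\pts,\qts)\le(54Y^2/M)^g\le2^{-g}n$. As $M^{4g}>n/m$, this is at most $n(m/n)^c$.
\end{proof}

\section{Reduction to a Descent Lemma}\label{sec:reduction}

If there are few pinned distances, then the circles centered at points of $\pts$ contain many points of $\qts$. We will show that a configuration whose circles are too rich has a much smaller subconfiguration whose circles are nearly as rich. This cannot continue indefinitely.

\parag{Richness.} Let $\pts$ and $\qts$ be disjoint nonempty sets of $m$ and $n$ points. We no longer require $m\le n$. For $(p,q)\in\pts\times\qts$, let
$$\Gamma(p,q)=\{q'\in\qts:d(p,q')=d(p,q)\},\qquad k(p,q)=|\Gamma(p,q)|.$$
For a fixed $p$, the sets $\Gamma(p,q)$ partition $\qts$. We call them the \emph{classes} of $p$. Define
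$$\Sigma(\pts,\qts)=\sum_{p\in\pts}\ \sum_{\Gamma\text{ a class of }p}|\Gamma|^{1/2}=\sum_{p,q}k(p,q)^{-1/2},\qquad \kappa(\pts,\qts)=\left(\frac{mn}{\Sigma(\pts,\qts)}\right)^2.$$
We call $\kappa=\kappa(\pts,\qts)$ the \emph{richness} of the pair. Writing $\EE$ for the average over $\pts\times\qts$, we have $\EE\,k^{-1/2}=\kappa^{-1/2}$, and so $1\le\kappa\le n$. By Cauchy--Schwarz,
\begin{equation}\label{eq:cs}
\frac1m\sum_{p\in\pts}D(\{p\},\qts)\ge\frac{\Sigma(\pts,\qts)^2}{m^2n}=\frac n\kappa.
\end{equation}

\begin{prop}\label{prop:two}
If $m\ge2$, then $\kappa\le32\sqrt n$.
\end{prop}

\begin{proof}
There are distinct $p,p'\in\pts$ for which the average of $k(p,q)^{-1/2}+k(p',q)^{-1/2}$ over $q$ is at most $2\kappa^{-1/2}$. By Markov's inequality, at least $n/2$ points $q$ satisfy $k(p,q),k(p',q)\ge\kappa/16$. Each of $p,p'$ has at most $16n/\kappa$ classes this large. Circles with different centers share at most two points, so $n/2\le2(16n/\kappa)^2$.
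\end{proof}

We say that $(\pts,\qts)$ is \emph{regular} if
$$\frac1n\sum_{q}k(p,q)^{-1/2}\le2\kappa^{-1/2}\ \text{ for all }p,\qquad \frac1m\sum_{p}k(p,q)^{-1/2}\le2\kappa^{-1/2}\ \text{ for all }q.$$

\begin{lemma}[Descent]\label{lem:descent}
There are absolute constants $\Lambda\ge64$ and $0<c_0<1$ with the following property. Let $(\pts,\qts)$ be a regular pair of disjoint sets with algebraic coordinates, with $m\ge2$ and $\kappa\ge\Lambda\max\{1,\sqrt{n/m}\}$. Then there are nonempty $\pts'\subseteq\pts$ and $\qts'\subseteq\qts$ such that
$$2\le|\pts'|\le m\kappa^{-1/8},\qquad \frac{|\qts'|}{|\pts'|}\le\frac{n}{c_0m},\qquad \kappa(\pts',\qts')\ge c_0\kappa.$$
\end{lemma}

Assuming this lemma, we prove the main theorem.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $A=16\log(1/c_0)$, fix $L>1$, and put $\delta=A/\log L$. We claim that every disjoint pair with $m\ge2$ and $n\ge1$ satisfies
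\begin{equation}\label{eq:potential}
\Pi(\pts,\qts):=\frac{\kappa(\pts,\qts)}{m^{\delta}\max\{\sqrt{n/m},L\}}\le\Lambda.
\end{equation}
Suppose that some pair does not. The distinctness of its points and the pattern of equal distances are described by finitely many polynomial equations and inequations over $\QQ$. By Tarski's transfer principle, we may assume that all coordinates are real algebraic numbers. Passing to subsets, we may also assume that no pair of subsets with $|\pts'|\ge2$ and $|\qts'|\ge1$ has a larger value of $\Pi$. We have $\kappa>\Lambda\max\{\sqrt{n/m},L\}$. Hence $n\ge64$, and $m\ge4$ by Proposition \ref{prop:two}.

We check that this pair is regular. Write $\Sigma=\Sigma(\pts,\qts)$. By maximality, deleting a point $p$ leaves richness at most $\kappa\sqrt{m/(m-1)}$. Therefore
$$\sum_qk(p,q)^{-1/2}=\Sigma-\Sigma(\pts\setminus\{p\},\qts)\le\Sigma-(1-1/m)^{5/4}\Sigma\le2\Sigma/m.$$
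Deleting a point $q$ leaves richness at most $\kappa$. Since $\sqrt k-\sqrt{k-1}\ge\frac12k^{-1/2}$,
$$\frac12\sum_pk(p,q)^{-1/2}\le\Sigma-\Sigma(\pts,\qts\setminus\{q\})\le\Sigma/n.$$
Thus Lemma \ref{lem:descent} applies. The pair that it provides satisfies
$$\frac{\Pi(\pts',\qts')}{\Pi(\pts,\qts)}\ge c_0^{3/2}\kappa^{\delta/8}\ge c_0^{3/2}L^{\delta/8}=c_0^{-1/2}>1.$$
This contradicts maximality and proves \eqref{eq:potential}.

Now let $\pts,\qts$ be arbitrary sets with $2\le m\le n$. We may assume that $n\ge4$. Choose $\pts_0\subseteq\pts$ of size $\max\{2,\lfloor m/2\rfloor\}$, and let $\qts_0=\qts\setminus\pts_0$. Then $|\pts_0|\ge m/3$ and $|\qts_0|\ge n/2$. Put
$$u=\frac{\log m}{\log(n/m)+\sqrt{\log m}},\qquad \log L=\frac12\max\left\{\log(n/m),\sqrt{\log m}\right\}.$$
Then $m^\delta\le e^{4Au}$ and $L\le e^u\sqrt{n/m}$. By \eqref{eq:potential}, $\kappa(\pts_0,\qts_0)\lesssim e^{(4A+1)u}\sqrt{n/m}$. Applying \eqref{eq:cs} to $(\pts_0,\qts_0)$ completes the proof.
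\end{proof}

\parag{Main modifications.} Our proof of Lemma \ref{lem:descent} uses no theorem from \cite{OpenAI}, but its framework comes from that paper. This includes the passage to a number field, the additive identity \eqref{eq:overlap}, the use of an extremal configuration, and the idea of playing a variance estimate against the M\"obius map defined by a circle. The variance estimate is also a relative of Gallagher's larger sieve \cite{Gallagher}. We make the following changes.
\begin{enumerate}[label=(\roman*),itemsep=-1mm]
\item We replace random square grids by a M\"obius invariant family of cells. Together with a lower bound for heights of cross-ratios, this treats all places at once and avoids limits of configurations.
\item We turn the resulting inequality into a descent step that loses only a constant factor in the richness and in the ratio $n/m$.
\item When $n$ is much larger than $m$, a cell with a single center can hold a rich circle. We use polynomial partitioning to show that such cells are rare when $\kappa\ge\Lambda\sqrt{n/m}$. This is where the sharp order $\sqrt{mn}$ comes from.
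\end{enumerate}

\section{Cells, Heights, and Circles}\label{sec:cells}

Throughout this section, $(\pts,\qts)$ satisfies the hypotheses of Lemma \ref{lem:descent}. We take $\Lambda$ to be sufficiently large, and no implied constant depends on $\Lambda$. By Proposition \ref{prop:two},
\begin{equation}\label{eq:sizes}
n\ge\kappa\ge\Lambda,\qquad m\ge(\Lambda/32)^2.
\end{equation}
In Sections \ref{sub:cells} and \ref{sub:heights}, we construct a weighted family of subsets of $\pts\cup\qts$, called cells. In Sections \ref{sub:circles}--\ref{sub:small}, we show that a constant fraction of the weight lies in cells that contain a small part of $\pts$. In Section \ref{sub:descent}, we find $\pts'$ and $\qts'$ inside one such cell.

\subsection{Cells}\label{sub:cells}

Let $F\subset\CC$ be a number field containing $\mathrm i=\sqrt{-1}$ and all the coordinates. For a place $v$ of $F$, let $|\cdot|_v$ be the absolute value on the completion $F_v$ that extends the usual one on $\QQ_v$. Put $w_v=[F_v:\QQ_v]/[F:\QQ]$. Every infinite place is complex, and
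$$\sum_vw_v\log|z|_v=0\quad\text{for }z\in F\setminus\{0\},\qquad\sum_{v\text{ infinite}}w_v=1.$$
The first identity is the product formula.

Fix $v$. For $z\in F_v$, let $\|z\|=\max\{1,|z|_v\}$ if $v$ is finite, and $\|z\|=(1+|z|_v^2)^{1/2}$ if $v$ is infinite. For distinct points of $\PP^1(F_v)=F_v\cup\{\infty\}$, define the symmetric quantity
$$\langle z,z'\rangle=\log\frac{\|z\|\,\|z'\|}{|z-z'|_v},\qquad\langle z,\infty\rangle=\log\|z\|.$$
It is nonnegative, and $e^{-\langle z,z'\rangle}$ is the chordal distance. We define \emph{cells} $B\subset\PP^1(F_v)$, each with a \emph{depth} $r>0$, and a measure $\omega_v$ on the set of cells.
\begin{itemize}[itemsep=0mm]
\item If $v$ is finite, the cells of depth $r$ are the closed chordal balls of radius $e^{-r}$. They partition $\PP^1(F_v)$. The measure $\omega_v$ is $dr$ times the counting measure on the cells of depth $r$.
\item If $v$ is infinite, identify $\PP^1(\CC)$ with the unit sphere by stereographic projection. The chordal distance becomes half the Euclidean distance. The cells of depth $r$ are the caps $\{x:x\cdot\xi>\tanh r\}$ with $|\xi|=1$. The measure is $\omega_v=4\cosh^2r\,dr\,d\xi$, where $d\xi$ is the uniform probability measure on the sphere.
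\end{itemize}
A cell is \emph{shallow} if $v$ is infinite and $r<3$. All other cells are \emph{deep}. We ignore the null set of caps whose boundary passes through one of the finitely many points under discussion.

\begin{prop}\label{prop:cells}
The cells at $v$ have the following properties.
\begin{enumerate}[label=(\roman*),itemsep=-1mm]
\item The measure induced by $\omega_v$ on unordered partitions $\{B,B^c\}$ is invariant under the M\"obius group $\mathrm{PGL}_2(F_v)$.
\item For $z\ne z'$, the cells containing both $z$ and $z'$ have measure $\langle z,z'\rangle$.
\item The cells of depth at most $R$ that contain a given point have measure at most $2R$.
\item If a deep cell of depth $r$ contains distinct points $z,z'$, then $\langle z,z'\rangle\ge2r/3$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $v$ be finite. Then (ii)--(iv) follow from the ultrametric inequality. The set $\PP^1(F_v)$ is the set of ends of the Bruhat--Tits tree, on which $\mathrm{PGL}_2(F_v)$ acts by automorphisms \cite[Chapter II]{Serre}. The partitions $\{B,B^c\}$ are exactly those obtained by deleting an edge of the tree. Each has mass $-\log|\varpi|_v$, where $\varpi$ is a uniformizer. This gives (i).

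Let $v$ be infinite, and regard the sphere as the boundary of hyperbolic $3$-space with center $o$. A cell of depth $r$ is cut off by a plane at distance $r$ from $o$. The measure $\omega_v$ is the isometry invariant measure on planes, which gives (i). By Crofton's formula, with our normalization the planes separating two points have measure equal to the distance between these points (see \cite[Chapter 17]{Santalo}). Let $x,x'$ be the points at distance $R$ from $o$ on the rays towards $z,z'$. Let $\vartheta$ be the angle between the rays, and let $d$ be the distance from $x$ to $x'$. The planes separating $o$ from both $x$ and $x'$ have measure $R-d/2$. Since $\sinh(d/2)=\sinh R\,\sin(\vartheta/2)$, this tends to $-\log\sin(\vartheta/2)=\langle z,z'\rangle$ as $R\to\infty$, proving (ii).

The cells containing a given point have density $2\cosh^2r\,(1-\tanh r)=1+e^{-2r}$ with respect to $dr$, which gives (iii). A cell has chordal diameter $1/\cosh r\le e^{1-r}$, which gives (iv).
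\end{proof}

\subsection{Heights}\label{sub:heights}

For a point $s=(s_x,s_y)$, let $z_1(s)=s_x+\mathrm is_y$ and $z_2(s)=s_x-\mathrm is_y$. These are injective maps from $\pts\cup\qts$ to $F$, and
\begin{equation}\label{eq:factor}
d(p,q)^2=(z_1(q)-z_1(p))(z_2(q)-z_2(p)).
\end{equation}
For each $v$ and $j\in\{1,2\}$, choose a closed disc in $F_v$ of least radius that contains more than half of $z_j(\pts)$. Write it as $\{z:|z-c_{v,j}|_v\le|\rho_{v,j}|_v\}$ with $\rho_{v,j}\in F_v\setminus\{0\}$, and set
$$z_{v,j}(s)=(z_j(s)-c_{v,j})/\rho_{v,j}.$$
At all but finitely many places, the numbers $z_j(s)$ are integral and their differences are units. There we take $c_{v,j}=0$ and $\rho_{v,j}=1$.

From now on, a cell $B$ carries a label $(v,j)$, and $s\in B$ means that $z_{v,j}(s)\in B$. Let $\omega$ be the measure on all labelled cells that equals $w_v\omega_v$ on those with label $(v,j)$. Integrals are with respect to $\omega$ unless we indicate otherwise. We write $\langle s,s'\rangle_{v,j}=\langle z_{v,j}(s),z_{v,j}(s')\rangle$, and
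$$\alpha=\frac{|\pts\cap B|}{m},\qquad\beta=\frac{|\qts\cap B|}{n},\qquad\gamma=\frac{|\Gamma(p,q)\cap B|}{k(p,q)}.$$
Only $\gamma$ depends on the pair $(p,q)$, and $\EE\gamma=\beta$.

\begin{prop}\label{prop:half}
The shallow cells have total measure $O(1)$, and every deep cell has $\alpha\le1/2$.
\end{prop}

\begin{proof}
The first claim holds because the weights of the infinite places sum to $1$. For the second, by the choice of $z_{v,j}$, it suffices to show that a deep cell meeting the closed unit disc lies in a disc of smaller radius. At a finite place, such a cell lies in one residue class. At an infinite place, its chordal diameter is less than $1/10$. If it contains $z$ and $z'$ with $|z|\le1$, then $z'\ne\infty$ and $10|z-z'|\le\sqrt2(\sqrt2+|z-z'|)$. Thus $|z-z'|<1/4$.
\end{proof}

Define
$$\Phi_v(s)=\sum_{j=1}^2\log\|z_{v,j}(s)\|,\qquad\Phi(s)=\sum_vw_v\Phi_v(s),\qquad b=\frac12\sum_{v,j}w_v\log|\rho_{v,j}|_v,$$
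and call $h(s)=\Phi(s)+b$ the \emph{height} of $s$. For distinct $s,s'\in\pts\cup\qts$, Proposition \ref{prop:cells}(ii) and the product formula give
\begin{equation}\label{eq:overlap}
\omega\{B:s,s'\in B\}=\sum_{v,j}w_v\langle s,s'\rangle_{v,j}=h(s)+h(s').
\end{equation}
Let $h_\pts$ and $h_\qts$ be the averages of $h$ over $\pts$ and $\qts$, and put
$$W=1+h_\pts+h_\qts.$$
Since the left side of \eqref{eq:overlap} is nonnegative, we have $h_\pts,h_\qts\ge0$, $h(p)\ge-h_\qts$, and $h(q)\ge-h_\pts$. Together with regularity, this yields
\begin{equation}\label{eq:abs}
\EE|h(p)|\le2W,\qquad\EE|h(q)|\le2W,\qquad\EE\left[k^{-1/2}(|h(p)|+|h(q)|)\right]\le8W\kappa^{-1/2}.
\end{equation}

Identity \eqref{eq:overlap} applies only to distinct points, so we introduce the nonnegative quantities $\alpha_2=\alpha^2-\alpha/m$ and $\gamma_2=\gamma^2-\gamma/k$. Summing \eqref{eq:overlap} over the relevant pairs gives
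\begin{equation}\label{eq:moments}
\int\alpha\beta=h_\pts+h_\qts,\qquad\int\alpha_2\le2h_\pts,\qquad\int\gamma_2=2\left(1-\frac1k\right)\cdot\frac1k\sum_{q'\in\Gamma(p,q)}h(q').
\end{equation}

\subsection{Circles}\label{sub:circles}

Let $\chi:[0,1]\to[0,1]$ be $0$ on $[0,1/3]$, $1$ on $[2/3,1]$, and linear in between. Then $\chi(1-x)=1-\chi(x)$. Also,
\begin{equation}\label{eq:chi}
\chi(\gamma)\le18\gamma_2\qquad\text{when }k(p,q)\ge6.
\end{equation}
Let $\mu$ be the uniform probability measure on a finite set of at least three points of $\PP^1(F_v)$. For $z\ne z'$, define
\begin{equation}\label{eq:T}
T_\mu(z,z')=\langle z,z'\rangle+\int\chi(\mu(B))\big(1-\one_B(z)-\one_B(z')\big)\,d\omega_v.
\end{equation}
The function $\chi(\mu(B))$ is integrable, since it vanishes unless $B$ contains two points of the set. The factor multiplying it has absolute value at most $1$.

\begin{prop}\label{prop:invariant}
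For every M\"obius map $\sigma$ over $F_v$, we have $T_{\sigma_*\mu}(\sigma z,\sigma z')=T_\mu(z,z')$.
\end{prop}

\begin{proof}
By Proposition \ref{prop:cells}(ii), $T_\mu(z,z')$ is the integral of
$$\one_B(z)\one_B(z')\chi(\mu(B^c))+\one_{B^c}(z)\one_{B^c}(z')\chi(\mu(B)).$$
This expression is symmetric in $B$ and $B^c$, so Proposition \ref{prop:cells}(i) applies.
\end{proof}

For $U\subseteq\pts\cup\qts$, let $T^{v,j}_U$ denote $T_\mu$ for the uniform measure on $z_{v,j}(U)$, with points of the plane evaluated through $z_{v,j}$. Let $\Gamma=\Gamma(p,q)$ have at least six points, and let $\{j,j'\}=\{1,2\}$. By \eqref{eq:factor}, the product
$$(z_{v,j}(q')-z_{v,j}(p))\,(z_{v,j'}(q')-z_{v,j'}(p))$$
has the same nonzero value for all $q'\in\Gamma$. Hence there is a M\"obius map that sends $z_{v,j}(q')$ to $z_{v,j'}(q')$ for all $q'\in\Gamma$, and sends $z_{v,j}(p)$ to $\infty$. By Proposition \ref{prop:invariant},
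\begin{equation}\label{eq:circle}
T^{v,j}_\Gamma(p,q)=T^{v,j'}_\Gamma(\infty,q).
\end{equation}
As a first application, we bound $\Phi$ and the individual heights of the centers.

\begin{lemma}\label{lem:poles}
We have $\EE\,\Phi(q)\lesssim W$, and $|h(p)|\lesssim W$ for every $p\in\pts$.
\end{lemma}

\begin{proof}
Suppose that $k(p,q)\ge6$. Sum \eqref{eq:circle} over $v$ and $j$ with weights $w_v$. By \eqref{eq:overlap}, \eqref{eq:chi}, and \eqref{eq:T},
$$|h(p)+b|=|h(p)+h(q)-\Phi(q)|\le2\int\chi(\gamma)\le36\int\gamma_2.$$
Fix $p$. By regularity, at least half of the points $q$ have $k(p,q)\ge6$. By \eqref{eq:abs} and \eqref{eq:moments}, the average of $\int\gamma_2$ over $q$ is at most $4W$. Thus $|h(p)+b|\lesssim W$ for every $p$. Averaging over $p$ gives $|b|\lesssim W$, and both claims follow.
\end{proof}

\subsection{Cross-Ratios}\label{sub:cross}

For $p,p'\in\pts$ and $q,q'\in\qts$, define
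$$R_j=\frac{(z_j(p)-z_j(q))(z_j(p')-z_j(q'))}{(z_j(p)-z_j(q'))(z_j(p')-z_j(q))},\qquad J=\sum_{v,j}w_v\big|\log|R_j|_v\big|.$$
Since $\pts$ and $\qts$ are disjoint, $R_j$ is a nonzero element of $F$. Moreover,
\begin{equation}\label{eq:second}
-\log|R_j|_v=\langle p,q\rangle_{v,j}-\langle p',q\rangle_{v,j}-\langle p,q'\rangle_{v,j}+\langle p',q'\rangle_{v,j}.
\end{equation}
We write $\EE J$ for the average over all such quadruples, and we need two lower bounds for it. The first is a height gap of the kind proved by Beukers and Zagier \cite{BeukersZagier}. We include a short proof by their auxiliary polynomial method.

\begin{lemma}\label{lem:gap}
We have $\EE J\gtrsim1$.
\end{lemma}

\begin{proof}
Let $H$ be the set of $x=(x_{11},x_{12},x_{21},x_{22})\in(\CC\setminus\{0\})^4$ that satisfy
$$(x_{11}-1)(x_{22}-1)=(x_{12}-1)(x_{21}-1).$$
Put
$$G(x)=(x_{11}-x_{12})(x_{11}-x_{21})\prod_{i,l}(x_{il}-1),\qquad\lambda(x)=\sum_{i,l}\big|\log|x_{il}|\big|.$$
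We claim that $G(x)=0$ if $x\in H$ and $\lambda(x)=0$. Indeed, if no $x_{il}$ equals $1$, then $1/(x_{il}-1)=-1/2+\mathrm it_{il}$ with $t_{il}$ real. The equation of $H$ gives $t_{11}+t_{22}=t_{12}+t_{21}$ and $t_{11}t_{22}=t_{12}t_{21}$. So $t_{11}\in\{t_{12},t_{21}\}$, as claimed.

By compactness, $|G|\le1/e$ at all points of $H$ where $\lambda$ is sufficiently small. We always have $\log|G|\le6\lambda+6\log2$. Hence there is an absolute constant $C_1\ge6$ such that
\begin{equation}\label{eq:aux}
\log|G|\le-1+C_1\lambda\qquad\text{on }H.
\end{equation}

Now take distinct $a_0,a_1,a_2\in z_1(\pts)$ and distinct $b_0,b_1,b_2\in z_1(\qts)$. For $i,l\in\{1,2\}$, let
$$x_{il}=\frac{(a_i-b_l)(a_0-b_0)}{(a_i-b_0)(a_0-b_l)}=1+\frac{a_i-a_0}{a_i-b_0}\cdot\frac{b_l-b_0}{a_0-b_l}.$$
The second expression shows that $x$ satisfies the equation of $H$, and that $G(x)\ne0$. Let $\lambda_v=\sum_{i,l}|\log|x_{il}|_v|$. At a finite place, $\log|G(x)|_v\le6\lambda_v$. At an infinite place, \eqref{eq:aux} applies. The product formula for $G(x)$ now gives $\sum_vw_v\lambda_v\ge1/C_1$.

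Each $x_{il}$ is a value of $R_1$. Averaging over the six points, the mean of $J$ over quadruples with $p\ne p'$ and $q\ne q'$ is at least $1/(4C_1)$. By \eqref{eq:sizes}, these are at least half of all quadruples.
\end{proof}

\begin{lemma}\label{lem:separate}
We have $\int\alpha\beta(1-\alpha)(1-\beta)\le\EE J+2$.
\end{lemma}

\begin{proof}
The left side is the average measure of the cells that contain $p,q$ and avoid $p',q'$. Only quadruples of distinct points contribute. Fix one, and fix $(v,j)$. Let $\omega^+$ be the $\omega_v$-measure of the partitions $\{B,B^c\}$ that separate $\{p,q\}$ from $\{p',q'\}$. Let $\omega^-$ be the measure of those that separate $\{p,q'\}$ from $\{p',q\}$. By \eqref{eq:second} and Proposition \ref{prop:cells}(ii),
$$\omega^+-\omega^-=\int(\one_B(p)-\one_B(p'))(\one_B(q)-\one_B(q'))\,d\omega_v=-\log|R_j|_v.$$
Both $\omega^+$ and $\omega^-$ are M\"obius invariant. We may therefore move the images of $p,p',q,q'$ to $0,\infty,z,z'$, with $\max\{|z|_v,|z'|_v\}=1$. If $|z|_v=1$, then
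$$\omega^+\le\langle0,z\rangle+\langle\infty,z'\rangle=\log\|z\|+\log\|z'\|.$$
If $|z'|_v=1$, the same bound holds for $\omega^-$. This bound is $0$ at a finite place and at most $\log2$ at an infinite place. Thus $\omega^+\le|\log|R_j|_v|$ at finite places, and $\omega^+\le|\log|R_j|_v|+1$ at infinite places. Summing with weights $w_v$ and averaging completes the proof.
\end{proof}

\subsection{Small Cells}\label{sub:small}

Let $\tau=\max\{\kappa^{-1/8},\Lambda/m\}$. By \eqref{eq:sizes}, $\tau\lesssim\Lambda^{-1/8}$. We call a cell \emph{small} if $\alpha\le\tau$, and \emph{large} otherwise. Put
$$S=\int_{\sm}\alpha\beta.$$

\begin{lemma}\label{lem:small}
We have $S\gtrsim W$.
\end{lemma}

The idea is as follows. If $S$ were negligible, then a typical class would be distributed among the cells in the same way as $\pts$. We could then replace $\Gamma$ by $\pts$ in \eqref{eq:circle}. The right side would no longer depend on $p$, and this would make $J$ too small.

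\begin{proof}
\emph{Step 1: a variance bound.} Define
$$V=\EE\int_{\la}(\alpha-\gamma)^2+\EE\int_{\sm}\gamma_2.$$
By \eqref{eq:abs} and \eqref{eq:moments},
\begin{equation}\label{eq:variance}
\EE\int(\alpha_2+\gamma_2-2\alpha\gamma)\le-2\,\EE[h(q)/k]\le16W\kappa^{-1/2}.
\end{equation}
The small cells contribute at least $\EE\int_{\sm}\gamma_2-2S$ to the left side. On a large cell, we write the integrand as $(\alpha-\gamma)^2-\alpha/m-\gamma/k$. There we have $\alpha/m\le\alpha^2/\Lambda$, and in particular $\alpha^2\le2\alpha_2$. Hence
\begin{equation}\label{eq:large}
\int_{\la}\alpha^2\le4W,\qquad\omega\{\text{large cells}\}\le4W\kappa^{1/4}.
\end{equation}
Since $\EE[1/k]\le\kappa^{-1/2}$, we get $\EE\int_{\la}(\alpha/m+\gamma/k)\le4W/\Lambda+4W\kappa^{-1/4}$. Now \eqref{eq:variance} gives
\begin{equation}\label{eq:V}
V\le2S+O(W\Lambda^{-1/4}).
\end{equation}

\emph{Step 2: an upper bound for $\EE J$.} For a pair with $k(p,q)\ge6$, let $\eta(p,q)=\int|\chi(\alpha)-\chi(\gamma)|$. For other pairs, let $\eta(p,q)=0$. On a small cell $\chi(\alpha)=0$, so the integrand is at most $18\gamma_2$ by \eqref{eq:chi}. On a large cell, it is at most $3|\alpha-\gamma|$, and it vanishes unless $\alpha+|\alpha-\gamma|>1/3$. It is therefore at most $9\alpha|\alpha-\gamma|+9(\alpha-\gamma)^2$. By Cauchy--Schwarz and \eqref{eq:large},
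$$\EE\,\eta\le18\big(V+\sqrt{VW}\big).$$
Replacing $\Gamma$ by $\pts$ on both sides of \eqref{eq:circle} and using \eqref{eq:T}, we obtain
\begin{equation}\label{eq:approx}
\sum_{v,j}w_v\left|T^{v,j}_\pts(p,q)-T^{v,j'}_\pts(\infty,q)\right|\le2\eta(p,q)\qquad\text{when }k(p,q)\ge6.
\end{equation}

Consider a quadruple for which all four pairs $(p,q)$, $(p',q)$, $(p,q')$, $(p',q')$ have $k\ge6$, and take the alternating sum over these pairs as in \eqref{eq:second}. The terms $T^{v,j'}_\pts(\infty,\cdot)$ cancel. In the terms $T^{v,j}_\pts$, the integrals from \eqref{eq:T} cancel, which leaves $-\log|R_j|_v$. By \eqref{eq:approx},
$$J\le2\big(\eta(p,q)+\eta(p',q)+\eta(p,q')+\eta(p',q')\big).$$
For an arbitrary quadruple, \eqref{eq:overlap} and \eqref{eq:second} give
$$J\le2\big(|h(p)|+|h(p')|+|h(q)|+|h(q')|\big).$$
By \eqref{eq:abs}, the quadruples with $k(p,q)<6$ therefore contribute at most $\sqrt6\,\EE[k(p,q)^{-1/2}J]\lesssim W\kappa^{-1/2}$ to $\EE J$. The other three pairs are handled in the same way. We conclude that
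\begin{equation}\label{eq:J}
\EE J\lesssim V+\sqrt{VW}+W\Lambda^{-1/2}.
\end{equation}

\emph{Step 3: comparison with $W$.} Recall that $W=1+\int\alpha\beta$. The shallow cells contribute $O(1)$ to the integral, and the small cells contribute $S$. Every remaining cell is large and has $\alpha\le1/2$, by Proposition \ref{prop:half}. If it has $\beta\le3/4$, then $\alpha\beta\le8\alpha\beta(1-\alpha)(1-\beta)$. Otherwise,
$$\alpha\beta\le1/2\le8(\alpha-\beta)^2\le8\,\EE(\alpha-\gamma)^2.$$
By Lemma \ref{lem:separate}, $W\lesssim1+S+V+\EE J$. Lemma \ref{lem:gap} allows us to drop the term $1$. Inserting \eqref{eq:J} and absorbing $\sqrt{VW}$ by the AM--GM inequality, we find that $W\lesssim S+V+W\Lambda^{-1/2}$. By \eqref{eq:V}, $W\lesssim S+W\Lambda^{-1/4}$. The lemma follows when $\Lambda$ is large.
\end{proof}

\subsection{The Descent}\label{sub:descent}

The last tool that we need is polynomial partitioning.

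\begin{theorem}[\cite{GuthKatz}]\label{thm:partition}
For every set of $n$ points in $\RR^2$ and every integer $N\ge1$, there is a nonzero polynomial $f$ of degree at most $N$ such that each connected component of $\RR^2\setminus\VV(f)$ contains $O(n/N^2)$ of the points.
\end{theorem}

\begin{proof}[Proof of Lemma \ref{lem:descent}]
For a cell $B$ of depth $r$ at the place $v$, let
$$\pts_B=\pts\cap B,\qquad\qts_B=\{q\in\qts\cap B:\Phi_v(q)\le r/3\}.$$
Denote their sizes by $m_B$ and $n_B$. Let $\GG$ be the set of small deep cells for which both sets are nonempty. For $B\in\GG$, write $\kappa_B=\kappa(\pts_B,\qts_B)$.

\emph{Step 1: a random cell.} The small shallow cells contribute $O(\tau)$ to $S$. By Proposition \ref{prop:cells}(iii), the cells $B$ with $q\in B$ and $q\notin\qts_B$ have measure at most $12\Phi(q)$. Lemmas \ref{lem:poles} and \ref{lem:small} now give
$$Z:=\int_\GG m_Bn_B\ge mn\big(S-O(\tau)-12\tau\,\EE\,\Phi(q)\big)\gtrsim mnW.$$
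By \eqref{eq:moments}, $Z$ is finite. Let $\nu$ be the probability measure $Z^{-1}m_Bn_B\,d\omega$ on $\GG$.

\emph{Step 2: the richness and the ratio.} By \eqref{eq:factor}, the quantity
$$t_v=\langle p,q\rangle_{v,1}+\langle p,q\rangle_{v,2}-\Phi_v(q)=\Phi_v(p)-\log\left|\frac{d(p,q)^2}{\rho_{v,1}\rho_{v,2}}\right|_v$$
depends only on $p$ and the class $\Gamma=\Gamma(p,q)$. Suppose that $B\in\GG$ has depth $r$ at the place $v$, that $p\in B$, and that $\Gamma$ meets $\qts_B$. Evaluating $t_v$ at a point of $\Gamma\cap\qts_B$ and using Proposition \ref{prop:cells}(iv), we get $t_v\ge2r/3-r/3=r/3$. By Proposition \ref{prop:cells}(iii) and \eqref{eq:overlap},
$$\omega\{B\in\GG:p\in B,\ \Gamma\cap\qts_B\ne\emptyset\}\le12\sum_vw_v\max\{t_v,0\}\le12(h(p)+h(q))$$
for every $q\in\Gamma$. In each such cell, the class $\Gamma$ of $p$ contributes at most $|\Gamma|^{1/2}$ to $\Sigma(\pts_B,\qts_B)$. Averaging the last bound over $q\in\Gamma$, summing over all classes, and using \eqref{eq:abs},
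$$\int_\GG\Sigma(\pts_B,\qts_B)\le12\sum_{p,q}k(p,q)^{-1/2}(h(p)+h(q))\lesssim mnW\kappa^{-1/2}.$$
Also, \eqref{eq:overlap} gives $\int_\GG n_B(n_B-1)\le2n^2W$. Dividing both estimates by $Z$, we obtain
$$\int\kappa_B^{-1/2}\,d\nu\lesssim\kappa^{-1/2},\qquad\int\frac{n_B-1}{m_B}\,d\nu\lesssim\frac nm.$$
Call $B\in\GG$ \emph{good} if each of these two integrands is at most four times its mean. By Markov's inequality, the good cells have $\nu$-measure at least $1/2$. A good cell has $n_B\ge\kappa_B\gtrsim\Lambda$, and in particular $n_B\ge2$. Thus every good cell satisfies
\begin{equation}\label{eq:good}
\kappa_B\gtrsim\kappa,\qquad n_B/m_B\lesssim n/m.
\end{equation}

\emph{Step 3: cells with one center.} Apply Theorem \ref{thm:partition} to $\qts$ with $N=\lceil\sqrt{n/m}\,\rceil$, and note that $N\le2\kappa/\Lambda$. Call two distinct points of $\qts$ \emph{neighbors} if they lie in the same component of $\RR^2\setminus\VV(f)$. Every point has $O(m)$ neighbors. Call $(p,q)$ \emph{exceptional} if exactly one circle through $q$ is contained in $\VV(f)$, and this circle is centered at $p$. Every $q$ belongs to at most one exceptional pair.

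Let $X_B$ be the number of ordered pairs of neighbors in $\qts_B$, and let $Y_B$ be the number of exceptional pairs in $\pts_B\times\qts_B$. By \eqref{eq:overlap}, \eqref{eq:abs}, and Lemma \ref{lem:poles}, we have $\int_\GG X_B\lesssim mnW$ and $\int_\GG Y_B\lesssim nW$. Since $\Lambda\le m$ by \eqref{eq:sizes},
\begin{equation}\label{eq:XY}
\int_\GG(X_B+\Lambda Y_B)\lesssim Z.
\end{equation}

Let $B$ be a good cell with $\pts_B=\{p\}$. By Markov's inequality, at least half of $\qts_B$ lies on circles centered at $p$ that contain at least $\kappa_B/4$ points of $\qts_B$. Consider one such circle, with $l\ge\kappa_B/4\gtrsim\Lambda N$ points of $\qts_B$. There are two cases.
\begin{enumerate}[label=(\roman*),itemsep=0mm]
\item The circle is not contained in $\VV(f)$. By B\'ezout's theorem, it meets $\VV(f)$ in at most $2N$ points. So at least $l/2$ of its $l$ points are distributed among at most $2N$ components. By Cauchy--Schwarz, they form at least $l^2/(8N)-l\gtrsim\Lambda l$ ordered pairs of neighbors.
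\item The circle is contained in $\VV(f)$. As $\VV(f)$ contains at most $N/2$ circles, at most $N$ of the $l$ points lie on a second one. So at least $l/2$ of them form exceptional pairs with $p$.
\end{enumerate}
Summing over these concentric circles gives $X_B+\Lambda Y_B\gtrsim\Lambda n_B=\Lambda m_Bn_B$. By \eqref{eq:XY}, the good cells with $m_B=1$ have $\nu$-measure $O(1/\Lambda)$. Hence there is a good cell $B$ with $m_B\ge2$.

\emph{Step 4: conclusion.} For this cell, Proposition \ref{prop:two} and \eqref{eq:good} give
$$\Lambda^2\,\frac nm\le\kappa^2\lesssim\kappa_B^2\lesssim n_B\lesssim m_B\,\frac nm.$$
Thus $m_B\gtrsim\Lambda^2$, and so $m_B>\Lambda$. Since $B$ is small, we also have $m_B\le\max\{m\kappa^{-1/8},\Lambda\}$. It follows that $m_B\le m\kappa^{-1/8}$. Together with \eqref{eq:good}, this shows that $\pts'=\pts_B$ and $\qts'=\qts_B$ have all the required properties.
\end{proof}

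\begin{thebibliography}{CMP+26}

\bibitem[ABG+26]{Remarks}
N.~Alon, T.~F.~Bloom, W.~T.~Gowers, D.~Litt, W.~Sawin, A.~Shankar, J.~Tsimerman, V.~Wang, and M.~M.~Wood.
Remarks on the disproof of the unit distance conjecture. arXiv:2605.20695, 2026.

\bibitem[BZ97]{BeukersZagier}
F.~Beukers and D.~Zagier. Lower bounds of heights of points on hypersurfaces. {\em Acta Arith.}, 79:103--111, 1997.

\bibitem[CMP+26]{CMPSY}
E.~Croot, J.~Mao, C.~Pohoata, A.~Sheffer, and C.~H.~Yip. A combinatorial large sieve for Sidon sets, distances, and norm forms. arXiv:2606.17487, 2026.

\bibitem[Ele95]{Elekes}
G.~Elekes. Circle grids and bipartite graphs of distances. {\em Combinatorica}, 15:167--174, 1995.

\bibitem[Erd46]{Erdos}
P.~Erd\H{o}s. On sets of distances of $n$ points. {\em Amer. Math. Monthly}, 53:248--250, 1946.

\bibitem[Gal71]{Gallagher}
P.~X.~Gallagher. A larger sieve. {\em Acta Arith.}, 18:77--81, 1971.

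\bibitem[GK15]{GuthKatz}
L.~Guth and N.~H.~Katz. On the Erd\H{o}s distinct distances problem in the plane. {\em Annals of Mathematics}, 181:155--190, 2015.

\bibitem[HMR21]{HMR}
F.~Hajir, C.~Maire, and R.~Ramakrishna. Cutting towers of number fields. {\em Ann. Math. Qu\'ebec}, 45:321--345, 2021.

\bibitem[KT04]{KatzTardos}
N.~H.~Katz and G.~Tardos. A new entropy inequality for the Erd\H{o}s distance problem. {\em Contemporary Mathematics}, 342:119--126, 2004.

\bibitem[LPZ26]{LPZ}
S.~Lee, C.~Pohoata, and D.~G.~Zhu. The Minkowski grid has robustly many repeated distances. arXiv:2607.05374, 2026.

\bibitem[Mat21]{Mathialagan}
S.~Mathialagan. On bipartite distinct distances in the plane. {\em Electron. J. Combin.}, 28(4):P4.33, 2021. arXiv:1912.01883.

\bibitem[Ope26]{OpenAI}
OpenAI. The weak pinned planar distance theorem. Preprint, \texttt{github.com/openai/math}, September 2026.

\bibitem[Poh26]{Pohoata}
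C.~Pohoata. Split primes and the Elekes--R\'onyai problem. arXiv:2606.13619, 2026.

\bibitem[San76]{Santalo}
L.~A.~Santal\'o. {\em Integral Geometry and Geometric Probability}. Addison-Wesley, 1976.

\bibitem[Ser80]{Serre}
J.-P.~Serre. {\em Trees}. Springer, 1980.

\bibitem[Sz\'e97]{Szekely}
L.~Sz\'ekely. Crossing numbers and hard Erd\H{o}s problems in discrete geometry. {\em Combin. Probab. Comput.}, 6:353--358, 1997.

\end{thebibliography}
\end{document}
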